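\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[a4paper,twoside=false,vmargin={2cm,3cm},includehead]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\OKx}{\mathcal{O}_K^{\times}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}

\title[Partition regularity of pairs in rings of integers]{A short proof of partition regularity of pairs in rings of integers}
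\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of a theorem of Donoso, Ferr\'e Moragues, Koutsogiannis and Sun on the density regularity of pairs for equations whose solutions factor into linear forms over an imaginary quadratic ring of integers. The proof works in every number field, and it uses neither analytic number theory nor higher order Fourier analysis. We average over the affine group of the field, and combine Gallai's theorem with the convergence of double ergodic averages.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Partition and density regularity}
Ramsey theory asks which equations have a monochromatic solution however their domain is colored with finitely many colors. Schur \cite{Schur} showed that $x+y=z$ has this property over $\N$, and Rado \cite{Rado} settled the linear case. Much less is known in degree two, where the test case is the question of Erd\H{o}s and Graham on $x^2+y^2=z^2$ (see \cite{Gr07}). A more accessible problem asks that only two of the three variables share a color.

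Throughout, $K$ is a number field, $\OK$ is its ring of integers, and $\OKx:=\OK\setminus\{0\}$. A \emph{multiplicative F\o lner sequence} is a sequence $\Phi=(\Phi_M)$ of nonempty finite subsets of $\OKx$ with $|\Phi_M\cap u^{-1}\Phi_M|/|\Phi_M|\to1$ for each $u\in\OKx$. For $\Lambda\subseteq\OKx$ we put
\[
\overline d_\Phi(\Lambda):=\limsup_{M\to\infty}\frac{|\Lambda\cap\Phi_M|}{|\Phi_M|},
\]
and we say that $\Lambda$ has \emph{positive multiplicative density} if $\overline d_\Phi(\Lambda)>0$ for some $\Phi$.

\begin{definition}\label{d:regular}
Let $q\colon\OK^3\to\C$. The equation $q(x,y,z)=0$ is \emph{density regular over $\OK$ in $(x,y)$} if, for each $\Lambda\subseteq\OKx$ of positive multiplicative density, it has a solution in distinct $x,y,z\in\OKx$ with $x,y\in\Lambda$. It is \emph{partition regular over $\OK$ in $(x,y)$} if each finite coloring of $\OK$ admits such a solution with $x$ and $y$ of one color.
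\end{definition}

The first property implies the second, because some color class has positive multiplicative density.

Consider the equation $ax^2+by^2+cz^2=0$. Frantzikinakis and Host \cite{FH17} proved its regularity in $(x,y)$ over the integers when $-ac$, $-bc$ and $-(a+b)c$ are all squares, and Sun \cite{S18,S23} carried this over to number fields. Over the integers, Frantzikinakis, Klurman and Moreira removed the third condition in \cite{FKM1}, and showed in \cite{FKM2} that one of the first two suffices. Donoso, Ferr\'e Moragues, Koutsogiannis and Sun \cite{DFKS} then removed the third condition in imaginary quadratic fields, and asked what happens in real quadratic ones. We reprove their result by an argument that does not depend on the field.

\begin{theorem}\label{t:diagonal}
Let $K$ be a number field, and let $a,b,c\in\OKx$ be such that $-ac$ and $-bc$ are squares in $\OK$. Then $ax^2+by^2+cz^2=0$ is density regular, and hence partition regular, over $\OK$ in $(x,y)$.
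\end{theorem}

As in \cite{DFKS}, this is a special case of a result on products of linear forms. That result is the main theorem of \cite{DFKS}, and we obtain it as Corollary~\ref{c:main}.

\subsection{Ergodic and combinatorial tools}
The problem reduces to averaging $\chi(t+\alpha)\chi(t+\beta)\overline{\chi}(t)$ over $t$, for all characters $\chi$ of $K^\times$. This spectral reduction is taken from \cite{FH17,FKM1}, and its principle goes back to Kamae and Mend\`es France \cite{KMF}.

In \cite{DFKS}, following \cite{FKM1}, the characters are divided into aperiodic and pretentious ones by means of Hal\'asz's theorem for ideals. The aperiodic ones are handled by the Gowers uniformity results of \cite{S23}, which rest on the inverse theorem and on equidistribution in nilmanifolds. The pretentious ones need a Tur\'an--Kubilius inequality, a concentration estimate, and a weight for the Archimedean characters. The recent treatments of the integer case by Leng \cite{Leng} and Xiao \cite{Xiao}, which prove more in other directions, also combine Gowers uniformity with concentration estimates.

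We use none of these tools, and we treat all nontrivial characters alike. Let $t$ be averaged in a way that is invariant under both translations and dilations of $K$, and let $c(n)$ be the average of $\chi(t+\alpha n)\chi(t+\beta n)\overline\chi(t)$. There are three steps.
\begin{enumerate}[label=(\roman*)]
\item By dilation invariance, $c(n)=c(1)\chi(n)$.
\item By translation invariance, $c$ is a triple correlation sequence of a measure preserving action of $(K,+)$. Hence it has the same mean along all additive F\o lner sequences.
\item By Gallai's theorem, $\chi$ is almost constant along some additive F\o lner sequence. Dilating that sequence changes the mean of $\chi$. Hence $c(1)=0$.
\end{enumerate}

Each step has a precedent. Affinely invariant averages in fields were brought into Ramsey theory by Bergelson and Moreira \cite{BM17}. Playing a functional equation like (i) against the structure of correlation sequences is the strategy of Tao and Ter\"av\"ainen \cite{TT19} for the odd order logarithmic Chowla conjecture. There the equation comes from the entropy decrement argument, and the structure from nilsequences. The convergence in (ii) is due to Furstenberg \cite{Fu77} for $\Z$, and was extended to amenable groups in \cite{BMZ}; we include the standard proof. The use of Ramsey theory in (iii) comes from the work of Berrizbeitia \cite{Be91}, Bergelson and Shapiro \cite{BS92} and Turnwald \cite{Tu94} on multiplicative subgroups of finite index. Our contribution is the observation that these ideas together prove the theorem.

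\subsection{Organization of the paper}
Section~\ref{s:statements} states the results and lists the five textbook facts that we assume. Section~\ref{s:reduction} reduces the main theorem to a statement about one character. Section~\ref{s:averages} supplies steps (ii) and (iii), and Section~\ref{s:proof} completes the proof.

\section{Precise statements of the main results}\label{s:statements}

\subsection{The main density regularity result and applications}
Identify $\OK^2$ with $\Z^{2[K:\Q]}$, fix a norm, and let $B_T$ be the set of points of $\OK^2$ of norm at most $T$. A set $G\subseteq\OK^2$ has \emph{positive lower density} if $\liminf_{T\to\infty}|G\cap B_T|/|B_T|>0$, and \emph{density zero} if this ratio tends to $0$. Neither notion depends on the norm. The zero set of a nonzero polynomial in $K[m,n]$ has density zero.

\begin{theorem}\label{t:main}
Let $K$ be a number field and let $L_1,\dots,L_4$ be pairwise linearly independent linear forms in two variables with coefficients in $\OK$. Let $\Lambda\subseteq\OKx$ satisfy $\delta:=\overline d_\Phi(\Lambda)>0$, and let $0<\e<\delta^2$. Let $G$ be the set of $(m,n)\in\OK^2$ for which $u:=L_1(m,n)L_2(m,n)$ and $u':=L_3(m,n)L_4(m,n)$ are distinct and nonzero and
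\[
\overline d_\Phi\bigl(\{k\in\OKx\colon ku\in\Lambda,\ ku'\in\Lambda\}\bigr)>\delta^2-\e .
\]
Then $G$ has positive lower density.
\end{theorem}

\begin{definition}[cf.\ {\cite[Definition~2.1]{DFKS}}]
An \emph{$\OK$-factorization in $(x,y)$} of $q\colon\OK^3\to\C$ consists of forms $L_1,\dots,L_4$ as above and a map $P\colon\OK^2\to\OK$ such that
\[
x=kL_1(m,n)L_2(m,n),\qquad y=kL_3(m,n)L_4(m,n),\qquad z=kP(m,n)
\]
solves $q(x,y,z)=0$ for all $k,m,n\in\OK$. We call it \emph{nondegenerate} if the set on which $P$ agrees with one of $0$, $L_1L_2$, $L_3L_4$ has density zero. This is automatic when $P$ is a polynomial other than those three.
\end{definition}

\begin{corollary}\label{c:main}
Let $K$ be a number field and let $q\colon\OK^3\to\C$ admit an $\OK$-factorization in $(x,y)$. Then every $\Lambda\subseteq\OKx$ of positive multiplicative density contains distinct $x,y$ with $q(x,y,z)=0$ for some $z\in\OK$. If the factorization is nondegenerate, then $z$ can be taken outside $\{0,x,y\}$, so that $q(x,y,z)=0$ is density regular over $\OK$ in $(x,y)$.
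\end{corollary}

For imaginary quadratic $K$, this is \cite[Theorem~2.2]{DFKS}.

\begin{remark}
Nondegeneracy is not mentioned in \cite{DFKS}, but the requirement on $z$ in Definition~\ref{d:regular} cannot be met without some condition on $P$. For instance, $q(x,y,z)=z$ has a factorization with $P=0$ and has no solution with $z\neq0$. The argument of \cite{DFKS} does not examine $z$. It produces a set of $(m,n)$ of positive lower density that give distinct $x,y\in\Lambda$, and Theorem~\ref{t:main} contains that conclusion in full.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{c:main} and Theorem~\ref{t:diagonal} assuming Theorem~\ref{t:main}]
Each $(m,n)\in G$, with a suitable $k\in\OKx$, gives a solution with distinct $x,y\in\Lambda$. In the nondegenerate case we can choose $(m,n)\in G$ with $P(m,n)\notin\{0,u,u'\}$, and then $z\notin\{0,x,y\}$. This proves the corollary. If $r_1^2=-ac$ and $r_2^2=-bc$, then
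\[
x=kcr_2(m-n)(m+n),\qquad y=2kcr_1mn,\qquad z=kr_1r_2(m^2+n^2)
\]
is a nondegenerate factorization of $ax^2+by^2+cz^2$. This proves Theorem~\ref{t:diagonal}.
\end{proof}

\subsection{Correlations of multiplicative characters}
The affine maps $t\mapsto at+b$, with $a\in K^\times$ and $b\in K$, form a countable solvable group. Fix a left F\o lner sequence $(\F_N)$ in this group. For $s\in K$ and bounded $f\colon K\to\C$, write
\[
\E_{t\sim(N,s)}f(t):=\frac1{|\F_N|}\sum_{g\in\F_N}f(g(s)).
\]
For each affine map $h$ we have $|h\F_N\mathbin\triangle\F_N|=o(|\F_N|)$, and so
\begin{equation}\label{e:inv}
\lim_{N\to\infty}\,\sup_{s\in K}\Bigl|\E_{t\sim(N,s)}f(h(t))-\E_{t\sim(N,s)}f(t)\Bigr|=0 .
\end{equation}
A finite set $Z\subseteq K$ has arbitrarily many pairwise disjoint translates, so \eqref{e:inv} gives
\begin{equation}\label{e:finite}
\lim_{N\to\infty}\,\sup_{s\in K}\E_{t\sim(N,s)}\one_Z(t)=0 .
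\end{equation}

Let $\M$ be the compact group of characters of the discrete group $K^\times$. We extend each $\chi\in\M$ by $\chi(0):=0$, so that $\chi(uv)=\chi(u)\chi(v)$ for all $u,v\in K$.

\begin{theorem}\label{t:char}
Let $\alpha,\beta\in K^\times$ be distinct and let $\chi\in\M$ be nontrivial. Then
\[
\lim_{N\to\infty}\,\sup_{s\in K}\Bigl|\E_{t\sim(N,s)}\overline\chi(t)\,\chi(t+\alpha)\,\chi(t+\beta)\Bigr|=0 .
\]
\end{theorem}

For Pythagorean ratios over $\Q$, an averaging scheme that annihilates every nontrivial character is also constructed in \cite{Leng}, by the methods of \cite{FH17,FKM1}. The uniformity in $s$ is needed here only to obtain positive lower density.

\subsection{Notation and background}
We write $\E_{n\in H}$ for the average over a nonempty finite set $H$, and $\widehat\Gamma$ for the dual of a countable abelian group $\Gamma$. We assume the following facts and nothing deeper. For (B1)--(B4) see \cite{EW,Rudin}, and for (B5) see \cite[Section~2.3]{GRS}.
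\begin{enumerate}[label=(B\arabic*)]
\item Every countable solvable group has a left F\o lner sequence.
\item (Mean ergodic theorem.) The averages of a unitary representation of $\Gamma$ along any F\o lner sequence converge strongly to the projection onto the invariant vectors. In particular, the averages of a nontrivial character tend to $0$.
\item (Bochner--Herglotz.) Every positive definite function on $\Gamma$ has the form $n\mapsto\int\xi(n)\,d\sigma(\xi)$ for a finite positive measure $\sigma$ on $\widehat\Gamma$.
\item (Ergodic decomposition.) For a continuous action of $\Gamma$ on a compact metrizable space, every invariant probability measure is an integral of ergodic ones.
\item (Gallai; van der Waerden when $D=1$.) If $\Z^D$ is finitely colored and $H\subseteq\Z^D$ is finite, then $x+dH$ is monochromatic for some $x\in\Z^D$ and $d\in\N$.
\end{enumerate}
An \emph{additive F\o lner sequence} is a F\o lner sequence in $(K,+)$. If $(H_N)$ is one, then so are $(x_N+H_N)$ and $(aH_N)$, for any $x_N\in K$ and any fixed $a\in K^\times$.

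\section{Reduction of the density regularity result}\label{s:reduction}

In this section we prove Theorem~\ref{t:main} assuming Theorem~\ref{t:char}.

\subsection{Normalizing the linear forms}
Choose nonzero $v,w\in\OK^2$ with $L_4(v)=0$ and $L_3(w)=0$. Since the forms are pairwise independent, $v,w$ is a basis of $K^2$, and no other form vanishes at $v$ or at $w$. Hence
\begin{equation}\label{e:R}
\frac{L_1L_2}{L_3L_4}(tv+w)=\gamma\,\frac{(t+\alpha)(t+\beta)}{t}=:R(t),
\end{equation}
where $\alpha=L_1(w)/L_1(v)$, $\beta=L_2(w)/L_2(v)$ and $\gamma$ lie in $K^\times$. Moreover $\alpha\ne\beta$, since otherwise $L_1$ and $L_2$ would both vanish at $w-\alpha v$. Let $Z$ be the finite set consisting of $0,-\alpha,-\beta$ and the solutions of $R(t)=1$.

\subsection{The spectral measure}
Note that $\Phi$ is a F\o lner sequence in the group $K^\times$. Pass to a subsequence $(\Psi_M)$ along which $\Lambda$ has density $\delta$ and
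\[
\varphi(r):=\lim_{M\to\infty}\E_{k\in\Psi_M}\one_\Lambda(rk)\one_\Lambda(k)
\]
exists for all $r\in K^\times$. By the F\o lner property,
\begin{equation}\label{e:phi}
\lim_{M\to\infty}\E_{k\in\Psi_M}\one_\Lambda(uk)\one_\Lambda(u'k)=\varphi(u/u')\qquad(u,u'\in K^\times).
\end{equation}
Thus $\varphi$ is positive definite, and (B3) gives a measure $\sigma$ on $\M$ with $\varphi(r)=\int\chi(r)\,d\sigma(\chi)$. For each $J$, \eqref{e:phi} and the Cauchy--Schwarz inequality give
\[
\int_\M\Bigl|\E_{u\in\Phi_J}\chi(u)\Bigr|^2d\sigma(\chi)=\lim_{M\to\infty}\E_{k\in\Psi_M}\Bigl(\E_{u\in\Phi_J}\one_\Lambda(uk)\Bigr)^2\ge\delta^2 .
\]
Letting $J\to\infty$ and using (B2), we get $\sigma(\{1\})\ge\delta^2$.

\subsection{Averaging over the affine group}
Put
\[
\psi(t):=\int_\M\chi(\gamma)\,\overline\chi(t)\,\chi(t+\alpha)\,\chi(t+\beta)\,d\sigma(\chi).
\]
Then $\psi(t)=\varphi(R(t))$ for $t\notin\{0,-\alpha,-\beta\}$, and $\psi$ vanishes at these three points. In particular $0\le\psi\le1$. The average of the integrand over $t\sim(N,s)$ converges, uniformly in $s$, to $0$ when $\chi\ne1$ by Theorem~\ref{t:char}, and to $1$ when $\chi=1$ by \eqref{e:finite}. Apply dominated convergence to the supremum of the error over the countably many $s$. This gives
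\begin{equation}\label{e:limit}
\lim_{N\to\infty}\,\sup_{s\in K}\Bigl|\E_{t\sim(N,s)}\psi(t)-\sigma(\{1\})\Bigr|=0 .
\end{equation}
Let $E:=\{t\in K\setminus Z\colon\varphi(R(t))>\delta^2-\e\}$. Outside $E$ we have $\psi\le\delta^2-\e+\one_Z$. So by \eqref{e:finite}, \eqref{e:limit} and the bound $\sigma(\{1\})\ge\delta^2$, we can fix $N$ such that
\begin{equation}\label{e:syndetic}
\text{for every $s\in K$ there is $g\in\F_N$ with $g(s)\in E$.}
\end{equation}

By \eqref{e:R} and \eqref{e:phi}, the set $G$ contains every point of $\OK^2$ of the form $\lambda(tv+w)$ with $t\in E$ and $\lambda\in K^\times$. It remains to count such points. Let $Q\in\N$ be a common denominator for the coefficients of the maps $g(t)=at+b$ in $\F_N$, and define injective $\Z$-linear maps $\Theta_g\colon\OK^2\to\OK^2$ by
\[
\Theta_g(m,n):=Q\bigl((am+bn)v+nw\bigr).
\]
If $n\ne0$, then $\Theta_g(m,n)=Qn\,(g(m/n)v+w)$. By \eqref{e:syndetic}, this point lies in $G$ for at least one $g\in\F_N$. Choose $A\geq1$ with $\Theta_g(B_T)\subseteq B_{AT}$ for all $g\in\F_N$ and all $T$. Then
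\[
|G\cap B_{AT}|\ge(1-o(1))\,\frac{|B_T|}{|\F_N|}\qquad(T\to\infty).
\]
Since $|B_{AT}|=O(|B_T|)$, the set $G$ has positive lower density. \qed

\section{Additive averages}\label{s:averages}

\subsection{Averages of multiplicative characters}

\begin{proposition}\label{p:gallai}
For every $\chi\in\M$ there is an additive F\o lner sequence $(H_N)$ with $0\notin H_N$ and $\bigl|\E_{n\in H_N}\chi(n)\bigr|\to1$.
\end{proposition}

\begin{proof}
Start with any additive F\o lner sequence $(H'_N)$ with $|H'_N|\ge2$. Cut the unit circle into $N$ arcs of equal length. Color $u\in K^\times$ by the arc containing $\chi(u)$, and give $0$ a color of its own. The additive group generated by $H'_N$ is isomorphic to some $\Z^D$, so (B5) provides a monochromatic set $x_N+d_NH'_N$ with $d_N\in\N$. This set has at least two elements, so it omits $0$. Put
\[
H_N:=d_N^{-1}(x_N+d_NH'_N)=x_N/d_N+H'_N .
\]
These are translates of the $H'_N$, so they form an additive F\o lner sequence. Since $\chi$ is multiplicative, $\chi(H_N)$ lies in an arc of length $2\pi/N$.
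\end{proof}

\subsection{Averages of triple correlation sequences}

\begin{proposition}[cf.\ \cite{Fu77,BMZ}]\label{p:triple}
Let $(S_n)_{n\in K}$ be a continuous action of $(K,+)$ on a compact metrizable space, and let $\mu$ be an invariant probability measure. Let $f_0,f_1,f_2$ be bounded Borel functions, let $\alpha,\beta\in K^\times$ be distinct, and put
\[
c(n):=\int f_0\cdot S_{\alpha n}f_1\cdot S_{\beta n}f_2\,d\mu,
\]
where $S_nf:=f\circ S_n$. Then $\lim_{N}\E_{n\in H_N}c(n)$ exists for every additive F\o lner sequence $(H_N)$, and does not depend on the sequence.
\end{proposition}

\begin{proof}
Two F\o lner sequences can be interlaced, so it is enough to prove that the limit exists. By (B4) and dominated convergence, we may assume that $\mu$ is ergodic. Fix $f_0$ and $f_2$. The functions $f_1\in L^2(\mu)$ for which the limit exists form a closed subspace. It therefore suffices to treat eigenfunctions, and functions orthogonal to all eigenfunctions.

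If $S_nf_1=\xi(n)f_1$ for some $\xi\in\widehat K$, then $c(n)=\int f_0f_1\cdot\xi(\alpha n)S_{\beta n}f_2\,d\mu$. The limit exists by (B2) applied to the representation $n\mapsto\xi(\alpha n)S_{\beta n}$.

Now let $f_1$ be orthogonal to all eigenfunctions. For $j=1,2$, use (B3) to write $\langle S_nf_j,f_j\rangle=\int\xi(n)\,d\rho_j(\xi)$. The measure $\rho_1$ has no atoms, because by (B2)
\[
\rho_1(\{\xi\})=\lim_{N\to\infty}\Bigl\langle\E_{n\in H_N}\overline\xi(n)S_nf_1,\,f_1\Bigr\rangle=0 .
\]
Put $u_n:=S_{\alpha n}f_1\cdot S_{\beta n}f_2$. For $h,h'\in K$ we have
\[
\langle u_{n+h},u_{n+h'}\rangle=\int g_1\cdot S_{(\beta-\alpha)n}g_2\,d\mu,
\]
where $g_1:=S_{\alpha h}f_1\cdot\overline{S_{\alpha h'}f_1}$ is integrable and $g_2:=S_{\beta h}f_2\cdot\overline{S_{\beta h'}f_2}$ is bounded. The averages $\E_{n\in H_N}S_{(\beta-\alpha)n}g_2$ are uniformly bounded, and they converge in $L^2(\mu)$ to $\int g_2\,d\mu$ by (B2) and ergodicity. Hence
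\[
\lim_{N\to\infty}\E_{n\in H_N}\langle u_{n+h},u_{n+h'}\rangle=\int\xi(\alpha(h-h'))\,d\rho_1(\xi)\int\eta(\beta(h-h'))\,d\rho_2(\eta).
\]
For each fixed $J$, the F\o lner property and the Cauchy--Schwarz inequality now give
\begin{align*}
\limsup_{N\to\infty}\Bigl\|\E_{n\in H_N}u_n\Bigr\|_2^2
&\le\lim_{N\to\infty}\E_{n\in H_N}\Bigl\|\E_{h\in H_J}u_{n+h}\Bigr\|_2^2\\
&=\iint\Bigl|\E_{h\in H_J}\xi(\alpha h)\eta(\beta h)\Bigr|^2d\rho_1(\xi)\,d\rho_2(\eta).
\end{align*}
For each $\eta$ there is exactly one $\xi$ that makes the character $h\mapsto\xi(\alpha h)\eta(\beta h)$ trivial, and $\rho_1$ gives this $\xi$ no mass. So the integrand tends to $0$ almost everywhere as $J\to\infty$. It follows that $\E_{n\in H_N}u_n\to0$ in $L^2(\mu)$, and hence $\E_{n\in H_N}c(n)\to0$.
\end{proof}

\section{Proof of the correlation result}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:char}]
Suppose that the theorem fails. After passing to a subsequence of $(\F_N)$, we find points $s_N\in K$ with
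\[
C:=\lim_{N\to\infty}\E_{t\sim(N,s_N)}\overline\chi(t)\,\chi(t+\alpha)\,\chi(t+\beta)\ne0 .
\]
Let $X$ be the space of functions from $K$ to the closed unit disk, with the product topology and the shifts $(S_nx)(u):=x(u+n)$. Regard $\chi$ as a point of $X$. Along a further subsequence, the averages over $t\sim(N,s_N)$ of the point masses at $S_t\chi$ converge weak$^*$ to a probability measure $\mu$. By \eqref{e:inv} for translations, $\mu$ is shift invariant. With $f(x):=x(0)$, put
\[
c(n):=\int\overline f\cdot S_{\alpha n}f\cdot S_{\beta n}f\,d\mu=\lim_{N\to\infty}\E_{t\sim(N,s_N)}\overline\chi(t)\,\chi(t+\alpha n)\,\chi(t+\beta n).
\]
For $n\neq0$, \eqref{e:inv} lets us replace $t$ by $nt$ in the last average. This brings out the factor $\overline\chi(n)\chi(n)^2=\chi(n)$, so
\[
c(n)=C\chi(n)\qquad(n\in K^\times).
\]
Take $(H_N)$ from Proposition~\ref{p:gallai}, and take $a\in K^\times$ with $\chi(a)\ne1$. Then
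\[
\E_{n\in aH_N}c(n)-\E_{n\in H_N}c(n)=C\,(\chi(a)-1)\E_{n\in H_N}\chi(n).
\]
The left side tends to $0$ by Proposition~\ref{p:triple}, while the modulus of the right side tends to $|C|\,|\chi(a)-1|>0$. This is a contradiction.
\end{proof}

\subsection{Further discussions}

\subsubsection{Other fields and the positive integers}
Units, ideal classes and primes play no role above. In particular the proof covers real quadratic fields, where the infinite unit group obstructs the method of \cite{DFKS}.

The case $K=\Q$ also gives the theorem of \cite{FKM1} on the legs of Pythagorean triples in $\N$. Given $\Lambda\subseteq\N$ of positive upper density along a F\o lner sequence $(\Phi_M)$ of $(\N,\times)$, apply Theorem~\ref{t:main} to $\Lambda\cup(-\Lambda)$ and $(\Phi_M\cup(-\Phi_M))$, with $u=m^2-n^2$ and $u'=2mn$. Since $u=-u'$ only on a set of density zero, we obtain distinct elements $|ku|,|ku'|$ of $\Lambda$ whose squares sum to a square.

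\subsubsection{Limits of the method}
The argument is qualitative, and gives no bound comparable to that of \cite{Xiao}. It also needs both quadratic forms to split over $K$, since this is what makes $c(n)$ a correlation of shifts. It therefore does not reach the case in which only one of $-ac$ and $-bc$ is a square. That case is treated over the integers in \cite{FKM2}, and is posed as a problem for quadratic fields in \cite{DFKS}.

\end{document}
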